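# Faster Long-Step Interior Point Methods for Sparse Tall/Wide Linear Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider linear programs whose constraint matrix $A\in\mathbb R^{m\times n}$ has far more columns than rows. Chowdhury, Dexter, London, Avron and Drineas gave a sketching-based long-step interior point method (IPM) for this setting. It needs $O(n\log(1/\epsilon))$ iterations from a feasible start and $O(n^2\log(1/\epsilon))$ from an infeasible one. For general sparse matrices, the best known running time in terms of $\mathrm{nnz}(A)$ and $m$ is due to Lee and Sidford, and its leading term is $\sqrt m\,\mathrm{nnz}(A)$. We give a long-step primal-dual IPM that runs in
$$\widetilde O\big((m^{2/5}\,\mathrm{nnz}(A)+m^{26/5})\log(1/\epsilon)\big)$$
arithmetic operations from either kind of start. Its search directions come from small, sampled convex programs. An entropy term limits how far their solutions can move, so most constraints have to be examined only rarely.

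## 1 Introduction

Many linear programs (LPs) in data analysis have one dimension much larger than the other. Examples include basis pursuit, $\ell_1$-regularized classification and $\ell_\infty$ regression. We write the primal and dual problems as
$$\min\ c^\top x\quad\text{subject to}\quad Ax=b,\ x\ge0, \tag{1}$$
$$\max\ b^\top y\quad\text{subject to}\quad A^\top y+s=c,\ s\ge0, \tag{2}$$
where $A\in\mathbb R^{m\times n}$ has rank $m$ and no zero column. A triple $(x,y,s)$ is *strictly feasible* if it satisfies both sets of equations and $x,s>0$. Its duality gap is then $x^\top s=c^\top x-b^\top y$.

When $n\gg m$, work that is polynomial in $m$ alone is cheap, and the cost of an algorithm is governed by how often it reads $A$. Sketching allows one Newton system of an IPM to be solved in $\widetilde O(\mathrm{nnz}(A)+m^3)$ time. Chowdhury et al. [1] showed that a long-step IPM can use such inexact solves and still reduce the gap by a factor $\epsilon$ in $O(n\log(1/\epsilon))$ iterations.

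The weighted short-step method of Lee and Sidford [3, 4] needs only $\widetilde O(\sqrt m\log(1/\epsilon))$ iterations. This is the limit of the standard barrier analysis, since a polytope in $\mathbb R^m$ has no self-concordant barrier with parameter below $m$. We show that $A$ can nevertheless be read polynomially fewer than $\sqrt m$ times.

### 1.1 Our contributions

**Theorem 1.** *Let $(x^0,y^0,s^0)$ be strictly feasible, let $\chi=(x^0)^\top s^0/\min_j x^0_js^0_j$, and let $0<\epsilon\le1$. There is a randomized algorithm that, with probability at least $0.9$, returns a strictly feasible $(x,y,s)$ with $x^\top s\le\epsilon\,(x^0)^\top s^0$. It uses $O(\log n\cdot\log(\chi/\epsilon))$ outer iterations, each costing*
$$\widetilde O\big(m^{2/5}\,\mathrm{nnz}(A)+m^{26/5}\big)$$
*arithmetic operations.*

In the wide neighborhood of [1], with constant parameter $\gamma$, one has $\chi\le n/(1-\gamma)$. The dependence on $\chi$ is then absorbed by $\widetilde O$. Theorem 2 in Section 5 gives the same bound for infeasible starting points.

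The proof has three ingredients.

1. **Steps of length $\Theta(1/\log n)$.** We use a weighted wide neighborhood in which the slacks are replaced by slowly changing lower bounds. Given a suitable target point, one can take a step of this length and update the weights without leaving the neighborhood.

2. **Targets from sampled problems.** A target is an average of minimizers of convex functions with $\widetilde O(m^2)$ terms. The minimizers are allowed to violate a constraint by $O(K)$ times its slack. Averaging $\widetilde O(K)$ of them reduces the violation to a constant multiple.

3. **Lazy constraint checks.** Finding the larger violations by scanning all of $A$ would be too slow. We instead use the optimal value of the sampled problem as a clock and give each constraint a deadline on that clock. A short list, obtained by sketching with a threshold $\rho$, names the events that could invalidate the deadline.

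Up to logarithmic factors, one outer iteration reads $A$
$$K+\rho^{-2}+\frac{m\rho}{K}+\frac{m}{K^2} \tag{3}$$
times. The choice $K=m^{2/5}$, $\rho=m^{-1/5}$ gives Theorem 1.

### 1.2 Comparison with Related Work

The table gives total running times, with $N=\mathrm{nnz}(A)$ and logarithmic factors omitted.

| Method | Running time |
|---|---|
| Long-step, feasible / infeasible [1] | $n(N+m^3)$ / $n^2(N+m^3)$ |
| Inexact predictor-corrector [2] | $\sqrt n\,(N+m^3)$ |
| Lee and Sidford [3, 4] | $\sqrt m\,N+m^{5/2}$ |
| van den Brand et al. [5, 6] | $mn+m^{5/2}$ |
| **This paper** | $m^{2/5}N+m^{26/5}$ |

For $n\ge m^5$ our bound is $m^{2/5}N$. It improves on [4] by a factor $m^{1/10}$. It improves on [5, 6] whenever the average column has fewer than $m^{3/5}$ nonzeros.

The framework of [6] is parameterized by data structure costs, and it appears also to yield a leading term $\sqrt{mnN}$. We have not rederived that bound. Granting it, ours is smaller when the average column has fewer than $m^{1/5}$ nonzeros. To our knowledge, no bound $\widetilde O(m^{a}N+\mathrm{poly}(m))$ with $a<1/2$ was previously known for solving general LPs to high accuracy. We claim no improvement for dense or nearly square matrices.

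Faster algorithms are known in special cases. Problems with two nonzeros per column can be solved in nearly linear time when $n\gg m$ [7, 8]. For $\ell_\infty$ regression, about $m^{1/3}$ linear solves suffice if one accepts a polynomial dependence on $1/\epsilon$ [9]. The recent strongly polynomial algorithms (see [10], which builds on work of OpenAI) remove the dependence on accuracy, but their operation counts have much higher degree.

We borrow several ideas.

- Our weights are one-sided, regularized versions of the Lewis weights used in [3, 5, 6].
- Sampling constraints and doubling the weights of violated ones is Clarkson's method [11]. Objois and Vladu [12] develop a version that averages solutions.
- Paying for large violations with a potential is the idea behind width reduction [13]. Minimizing entropy over a growing set of constraints appears in totally corrective boosting [14].
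- The exact correction of an inexact linear solve follows Monteiro and O'Neal [15] and its sketched form in [1].
- Our lists are computed by CountSketch with bit tests [16, 17]. Heavy-hitter sketches and dyadic decompositions of time are also used in [5, 6], where the sketched vector is the change in the slacks. Here we sketch each constraint's representation in terms of a few sampled constraints.
- The deadlines resemble certificates in kinetic data structures [18], and the initialization is a classical big-$M$ construction [19].

## 2 Notation and Background

Vector inequalities and square roots are entrywise, $\circ$ is the entrywise product, $e_j$ is a unit vector, and $t_\pm=\max\{\pm t,0\}$. We count operations in exact real arithmetic, including square roots, logarithms and random draws.

Each randomized subroutine fails with probability $O(p)$, and $\widetilde O$ hides powers of $\log(n/p)$. In the main theorems $1/p$ is a large constant times the number of outer iterations. So $\widetilde O$ hides only powers of $\log n$ and $\log\log(\chi/\epsilon)$.

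Assume $n\ge2$, and let $a_j$ be the $j$-th column of $A$. In Sections 2–4 zero columns are allowed. We fix integers $\nu_j$ with $\max\{1,\mathrm{nnz}(a_j)\}\le\nu_j\le m$ and put
$$N=\sum_j\nu_j,\qquad \omega_j=\frac{m\nu_j}{N}\ge\frac1n .$$
For the input matrix, $\nu_j=\mathrm{nnz}(a_j)$.

Besides standard concentration inequalities, we use two known algorithms.

**Fact A (leverage scores [20, 21]).** *Given $v\in\mathbb R^n_{>0}$, all the numbers $a_j^\top(A\,\mathrm{diag}(v)A^\top)^{-1}a_j$ can be overestimated within a factor of two in $\widetilde O(N+m^3)$ time, with probability $1-p$.*

**Fact B (cutting planes [22]; see [23, §2.3]).** *Let $f$ be convex and differentiable, let $E\subset\mathbb R^m$ be an ellipsoid, and let $0<\epsilon'<1/2$. One can find $z\in E$ with $f(z)-\min_Ef\le\epsilon'(\max_Ef-\min_Ef)$ using $O(m\log(m/\epsilon'))$ evaluations of $f$ and $\nabla f$ and $O(m^4\log(m/\epsilon'))$ further operations.*

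**The neighborhood.** Set
$$\beta=\frac1{\log_2n},\quad \eta=\frac\beta{32},\quad \delta=\frac{\beta\eta}4,\quad \overline W=\frac{5m}\delta,\quad \Lambda=\frac4\eta,\quad G=24\Lambda\overline W .$$
Note that $G=\widetilde O(m)$. For positive *scales* $\sigma\in\mathbb R^n$ and *weights* $w\in\mathbb R^n$, define
$$\bar a_j=a_j/\sigma_j,\qquad \bar A=[\bar a_1\cdots\bar a_n],\qquad H=\sum_jw_j\bar a_j\bar a_j^\top,\qquad q_j=\bar a_j^\top H^{-1}\bar a_j .$$
A state $(x,y,s,\sigma,w,\mu)$ with $\mu>0$ belongs to $\mathcal N$ if

- **(N1)** $Ax=b$, $A^\top y+s=c$ and $0<\sigma\le s$;
- **(N2)** $x\circ\sigma\ge\mu w$ and $x^\top s\le G\mu$;
- **(N3)** $w\ge\omega$ and $W:=\sum_jw_j\le\overline W$;
- **(N4)** $q_j\le2(nw_j)^\beta$ for all $j$.

The numbers $w_jq_j$ are leverage scores, so each is at most $1$ and their sum is $m$. In $\mathcal N$ we therefore have $q_j\le4$: use (N4) if $w_j\le1$, and $q_j\le1/w_j$ otherwise.

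We write $\|z\|_H^2=z^\top Hz$, $\|r\|_*^2=r^\top H^{-1}r$ and $\|r\|_\sharp=\max_j|\bar a_j^\top H^{-1}r|$. Since $\|\bar a_j\|_*\le2$ and $\|r\|_*^2=\sum_jw_j(\bar a_j^\top H^{-1}r)^2$,
$$\|r\|_\sharp\le2\|r\|_*,\qquad \|r\|_*\le\sqrt W\,\|r\|_\sharp . \tag{4}$$

## 3 Sampled Direction Solver

Throughout this section a state in $\mathcal N$ is fixed. We compute the target point for one long step.

**Proposition 1.** *With probability $1-O(p)$, Algorithm 1 below runs in $\widetilde O(m^{2/5}N+m^{26/5})$ time and returns $(\hat x,\hat y,\hat s)$ such that*

- **(D1)** *$A\hat x=b$, $A^\top\hat y+\hat s=c$ and $c^\top\hat x-b^\top\hat y\le G\mu/2$;*
- **(D2)** *$\hat s\ge-\sigma$ and $\hat x\circ\sigma\ge-\mu w$;*
- **(D3)** *$\hat x_j\sigma_j\ge(\Lambda/2-1)\mu w_j$ whenever $\hat s_j\le5\sigma_j$.*

Put $K=m^{2/5}$, $\rho=m^{-1/5}$ and $T=\lceil4K\log_2(en)\rceil$. For $z\in\mathbb R^m$, define the scaled slacks and the scaled gap by
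$$t_j(z)=\frac{c_j-a_j^\top z}{\sigma_j}\quad(1\le j\le n),\qquad t_0(z)=\frac{c^\top x-b^\top z}\mu .$$
Write $t(z)=(t_1(z),\dots,t_n(z))$. Conditions (N1) and (N2) give
$$t_j(y)\ge1,\qquad w^\top t(y)\le t_0(y)\le G. \tag{5}$$

Let $\mathcal S$ be the family of sets $\{j\in[n]:t_j(z)<\theta\}$ with $z\in\mathbb R^m$ and $\theta\in\mathbb R$. These sets are cut out of $n$ points of $\mathbb R^{m+1}$ by halfspaces. The Sauer–Shelah lemma gives $|\mathcal S|\le(n+1)^{m+2}$.

### 3.1 The Sampled Subproblem

We use two samples of column indices, both drawn with probabilities $w_j/W$.

The *small sample* $i_1,\dots,i_D$ has size $D=\lceil CW\log(n/p)\rceil$ for a large constant $C$. Put $\kappa=W/D\le1/32$. Let $B$ be the matrix with rows $\bar a_{i_\ell}^\top$, and let $Q=\kappa B^\top B$. Define
$$L=2\ln(32G/\kappa),\qquad\lambda=\frac1{16L},\qquad\Gamma=\frac{2G}{\lambda\kappa}.$$
Then $\Gamma=\widetilde O(m)$, $\Gamma\ge32\max\{D,G\}$ and $\ln\Gamma\le L$.

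The *large sample* is $j_1,\dots,j_{D'}$, and $\kappa'=W/D'$. Finally, let
$$g(t)=\min\{1,(1-t/12)_+\},\qquad\phi(t)=\int_t^\infty g(\theta)\,d\theta .$$

**Lemma 1.** *With $D'=\widetilde O(m^2)$, the samples can be chosen in $\widetilde O(N+m^2)$ time so that the following hold with probability $1-O(p)$.*

- **(S1)** *$H/2\preceq Q\preceq2H$.*
- **(S2)** *The vector $r_1=\kappa\sum_\ell\bar a_{i_\ell}-\bar Aw$ satisfies $\|r_1\|_\sharp\le1/2$.*
- **(S3)** *$\kappa\sum_\ell t_{i_\ell}(y)\le2G$.*
- **(S4)** *For every $z$, the vector $r_2(z)=\sum_jw_jg(t_j(z))\bar a_j-\kappa'\sum_\ell g(t_{j_\ell}(z))\bar a_{j_\ell}$ satisfies $\Lambda\|r_2(z)\|_*\le G/(32\Gamma)$.*

The proof is in Appendix A. We assume (S1)–(S4) from now on.

Let $u_\ell(z)=1+t_{i_\ell}(z)$ for $1\le\ell\le D$. Define $\psi:\mathbb R\to\mathbb R$ by
$$\psi(1)=\psi'(1)=0,\qquad\psi''(u)=1/\min\{\Gamma,\max\{u,1/2\}\}.$$
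On $[1/2,\Gamma]$ this is the entropy function $u\ln u-u+1$.

For a working set $J\supseteq J_0:=\{i_1,\dots,i_D\}$, define
$$F_J(z)=\Big[t_0(z)+\frac{1+t_0(z)_-^2}2\Big]+\Lambda\kappa'\sum_{\ell=1}^{D'}\phi(t_{j_\ell}(z))+\lambda\kappa\sum_{\ell=1}^D\psi(u_\ell(z))+8G\sum_{j\in J}t_j(z)_-^2 .$$
All four terms are convex, differentiable and nonnegative. The first is the objective, the second produces the centering property (D3), the third limits movement, and the fourth enforces the constraints in $J$.

Let $Z_J=\{z:F_J(z)\le2G\}$, and note that $Z_J\subseteq Z_{J_0}$.

**Lemma 2.** *We have $F_J(y)\le2G-1$. Every $z\in Z_J$ satisfies*
$$t_j(z)\ge-\tfrac12\ \ (j\in J),\qquad\tfrac12\le u_\ell(z)\le\Gamma,\qquad\|u(z)\|_1\le2\Gamma .$$
*Moreover, $\|z-z'\|_H\le\Gamma$ for all $z,z'\in Z_{J_0}$.*

*Proof.* By (5) and (S3), $1\le u_\ell(y)\le1+2G/\kappa\le\Gamma$. Since $\psi'\le L$ on $[1,\Gamma]$, we get $\psi(u_\ell(y))\le Lt_{i_\ell}(y)$. Also $\phi\le6$ on $[0,\infty)$. Hence
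$$F_J(y)\le G+\tfrac12+6\Lambda W+2\lambda LG\le G+\tfrac12+\tfrac G4+\tfrac G8\le2G-1 .$$

Let $z\in Z_J$. The fourth term of $F_J$ gives $t_j(z)\ge-1/2$ for $j\in J$, and in particular $u_\ell(z)\ge1/2$. The third term gives $\sum_\ell\psi(u_\ell(z))\le\Gamma$. The function $\psi$ is strictly increasing on $[1,\infty)$, and $\psi(u)\ge u$ on $[e^2,\Gamma]$. Therefore $u_\ell(z)\le\Gamma$ and $\|u(z)\|_1\le\Gamma+e^2D\le2\Gamma$.

Finally, (S1) gives $\|z-z'\|_H^2\le2\kappa\|u(z)-u(z')\|_2^2\le32\kappa\Gamma^2\le\Gamma^2$. ∎

**Lemma 3.** *There is a procedure $\mathrm{Solve}(J)$ that runs in $\widetilde O(m^4+m^2|J|)$ time and returns $z\in Z_J$ with*
$$\|\nabla F_J(z)\|_*\le\xi:=\frac{\lambda\kappa}{\Gamma(n+T)} .$$

*Proof.* We have $b/\mu=\sum_j(x_j\sigma_j/\mu)\bar a_j$, so $\|b/\mu\|_*\le2G$. Thus $\nabla F_J$ is Lipschitz from $\|\cdot\|_H$ to $\|\cdot\|_*$ with constant $S=4G^2+\Lambda W+8W+64Gn$.

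By Lemma 2, $F_J$ has a global minimizer in the ellipsoid $E=\{z:\|z-y\|_Q\le2\Gamma\}$. Consequently $F_J$ varies by $O(S\Gamma^2)$ on $E$.

Use Fact B to reach additive error $\min\{1,\xi^2/(2S)\}$. The result lies in $Z_J$. The inequality $\|\nabla F_J(z)\|_*^2\le2S(F_J(z)-\min F_J)$ gives the gradient bound. There are $\widetilde O(m)$ evaluations, each costing $O(m(D+D'+|J|))$. ∎

### 3.2 Restoring Primal Feasibility

The gradient of $F_J$ supplies primal multipliers that satisfy $Ax=b$ only approximately. As in [1], we remove the error with a preconditioned iterative solve followed by an exact correction through the preconditioner.

**Lemma 4.** *Given $Q^{-1}$ and $r\in\mathbb R^m$, one can compute in $\widetilde O(N+m^2)$ time a vector $v=\mathrm{Lift}(r)$ with $\bar Av=r$ and $|v|\le2\|r\|_\sharp\,w$.*

*Proof.* Starting from $f=0$, repeat $f\leftarrow f+\frac12Q^{-1}(r-Hf)$. A product with $H$ costs $O(N)$. By (S1), each step multiplies the norm $\|r'\|_*$ of the residual $r'=r-Hf$ by at most $3/4$. By (4), after $O(\log(nW))$ steps we have $\|r'\|_*\le\|r\|_\sharp/(2+4nW)$. Set
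$$v=w\circ(\bar A^\top f)+\kappa\sum_\ell(\bar a_{i_\ell}^\top Q^{-1}r')\,e_{i_\ell}.$$
Then $\bar Av=Hf+r'=r$.

For the entrywise bound, note that $|\bar a_j^\top f|\le\|r\|_\sharp+2\|r'\|_*$ and $|\bar a_{i_\ell}^\top Q^{-1}r'|\le4\|r'\|_*$. Since $\kappa D=W$ and $w_j\ge1/n$,
$$|v_j|\le w_j\big(\|r\|_\sharp+(2+4nW)\|r'\|_*\big)\le2w_j\|r\|_\sharp .\qquad∎$$

**Lemma 5.** *From $z=\mathrm{Solve}(J)$ one can compute in $\widetilde O(N+m^2)$ time a vector $x^+$ with*
$$Ax^+=b,\qquad x^+_j\sigma_j\ge\big(\Lambda g(t_j(z))-1\big)\mu w_j\ \ \text{for all }j,\qquad c^\top x^+-b^\top z\le G\mu/2 .$$

*Proof.* The entropy term can produce negative multipliers on the small sample. To offset them we use the vector
$$d=\kappa\sum_\ell e_{i_\ell}-w-\mathrm{Lift}(r_1).$$
By (S2) and Lemma 4,
$$\bar Ad=0,\qquad\kappa\sum_\ell e_{i_\ell}-2w\le d\le\kappa\sum_\ell e_{i_\ell}. \tag{6}$$
Since $\bar Ad=0$, we have $d^\top t(z)=d^\top t(y)$. This is at most $2G$ by (6) and (S3).

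With $t_0$, $t$ and $u$ evaluated at $z$, define
$$\pi=(t_0)_-\frac{x\circ\sigma}\mu+16G\sum_{j\in J}(t_j)_-e_j+\Lambda\,w\circ g(t)-\lambda\kappa\sum_\ell(\ln u_\ell)e_{i_\ell}+\lambda Ld .$$
Differentiating $F_J$ shows that $\bar A\pi-b/\mu=\nabla F_J(z)+\Lambda r_2(z)$. Hence the residual $r=b/\mu-\bar A\pi$ satisfies
$$\|r\|_*\le\xi+\frac G{32\Gamma}\le\frac G{16\Gamma}.$$
Let $v=\mathrm{Lift}(r)$. By (4), $|v|\le w/8$. Put $x^+_j=\mu(\pi_j+v_j)/\sigma_j$. Then $Ax^+=b$.

**Lower bound.** The first two terms of $\pi$ are nonnegative. By (6) and $\ln u_\ell\le L$, the sum of the last two is at least $-2\lambda Lw=-w/8$. So $\pi+v\ge\Lambda\,w\circ g(t)-w/4$.

**Gap.** We have $(c^\top x^+-b^\top z)/\mu=(\pi+v)^\top t$. The first term of $\pi$ contributes $(t_0)_-t_0\le0$, and the second also contributes at most $0$. The third contributes at most $3\Lambda W\le G/8$, because $\theta g(\theta)\le3$ for all $\theta$. The fourth contributes at most $0$, because $(u-1)\ln u\ge0$. The fifth contributes at most $2\lambda LG=G/8$. By (5) and Lemma 2,
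$$v^\top t(z)=v^\top t(y)-r^\top(z-y)\le G/8+G/16 .$$
The total is less than $G/2$. ∎

### 3.3 Lazy Constraint Checks

The algorithm produces working sets $J_0\subseteq J_1\subseteq\cdots$ and points $z_k=\mathrm{Solve}(J_k)$, with $k\le n+T$. Write $u^k=u(z_k)$ and define the *clock*
$$\tau_k=\frac{F_{J_k}(z_k)}{\lambda\kappa}+\frac k{n+T}\in[0,2\Gamma].$$
Let $\bar u^k_\ell$ be the least element of $\{1,2,4,\dots\}$ that is at least $\max_{k'\le k}u^{k'}_\ell$. Each $\bar u_\ell$ changes at most $\log_2(2\Gamma)$ times.

**Lemma 6.** *For all $k<k'$,*
$$\big\|\sqrt{u^{k'}}-\sqrt{u^k}\big\|_2^2\le\tau_{k'}-\tau_k. \tag{7}$$
*In particular, the clock is nondecreasing. Moreover, $\|\bar u^k\|_1=\widetilde O(m)$ for all $k$.*

*Proof.* For $u,u'\in[1/2,\Gamma]$, the inequality $\ln(u'/u)\ge2(1-\sqrt{u/u'})$ gives
$$\psi(u')-\psi(u)-\psi'(u)(u'-u)=u'\ln(u'/u)-u'+u\ge(\sqrt{u'}-\sqrt u)^2 .$$
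The other terms of $F_{J_k}$ are convex, and $F_{J_{k'}}\ge F_{J_k}$. Lemmas 2 and 3 therefore give
$$F_{J_{k'}}(z_{k'})\ge F_{J_k}(z_k)-\xi\Gamma+\lambda\kappa\big\|\sqrt{u^{k'}}-\sqrt{u^k}\big\|_2^2 .$$
Since $\xi\Gamma/(\lambda\kappa)=1/(n+T)$, this proves (7).

The second claim follows from the Rademacher–Menshov argument. Consider the dyadic intervals $[i2^h,(i+1)2^h]$ contained in $[0,k]$. They have at most $P=1+\log_2(n+T)$ different lengths, and each $[0,k']$ with $k'\le k$ is a concatenation of at most $P$ of them. By Cauchy–Schwarz,
$$\max_{k'\le k}\Big(\sqrt{u^{k'}_\ell}-\sqrt{u^0_\ell}\Big)^2\le P\sum_{[k_1,k_2]\text{ dyadic}}\Big(\sqrt{u^{k_2}_\ell}-\sqrt{u^{k_1}_\ell}\Big)^2 .$$
Now sum over $\ell$. By (7), the intervals of any one length contribute at most $2\Gamma$ to the sum on the right. Since $\bar u^k_\ell\le2\max_{k'\le k}u^{k'}_\ell$, we obtain
$$\|\bar u^k\|_1\le4\|u^0\|_1+8P^2\Gamma=\widetilde O(m).\qquad∎$$

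Next we express every constraint through the small sample. Let $\alpha_j=\kappa BQ^{-1}\bar a_j\in\mathbb R^D$. These vectors are never formed explicitly. Since $B^\top\alpha_j=\bar a_j$,
$$t_j(z')-t_j(z)=\alpha_j^\top\big(u(z')-u(z)\big). \tag{8}$$
By (S1), $\|\alpha_j\|_2^2=\kappa\,\bar a_j^\top Q^{-1}\bar a_j\le8\kappa$, and
$$\sum_jw_j\alpha_{j\ell}^2=\kappa^2\,\bar a_{i_\ell}^\top Q^{-1}HQ^{-1}\bar a_{i_\ell}\le16\kappa^2 .$$
Using $w\ge\omega$, we conclude that
$$\|\alpha_j\|_2\le1\ \ \text{for all }j,\qquad\sum_j\nu_j\alpha_{j\ell}^2\le N/m\ \ \text{for all }\ell. \tag{9}$$

**Lemma 7.** *In $\widetilde O(\rho^{-2}N+m^3)$ time one can compute lists $\mathcal L_j\subseteq[D]$ of size $\widetilde O(\rho^{-2})$ such that, with probability $1-p$, $|\alpha_{j\ell}|<\rho$ for all $j$ and all $\ell\notin\mathcal L_j$.*

The proof is in Appendix A.

Define $V_j^k=\sum_\ell\alpha_{j\ell}^2\bar u^k_\ell$, which is nondecreasing in $k$. After each call to Solve we draw a fresh Johnson–Lindenstrauss matrix $\Pi$ with $\widetilde O(1)$ rows. We then form $\Pi\,\mathrm{diag}(\sqrt{\bar u^k})\,\kappa BQ^{-1}$ in $\widetilde O(m^2)$ time. Applying this matrix to $\bar a_j$ gives an estimate $\widetilde V^k_j\in[V^k_j,2V^k_j]$ in $\widetilde O(\nu_j)$ time. Each $\Pi$ is independent of the past, so all the estimates are correct with probability $1-p$. We assume below that the lists and the estimates are correct.

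To **check** $j$ at step $k$ means to compute $t_j(z_k)$ and $\widetilde V_j^k$, and to give $j$ the deadline
$$\tau_k+\min\Big\{\frac{K^2}{16\widetilde V^k_j},\ \frac K{2\rho}\Big\}. \tag{10}$$
The first term in the minimum is $+\infty$ if $\widetilde V^k_j=0$. An index $j\notin J$ is **due** in any of three cases:

- it has never been checked;
- the clock has passed its deadline;
- $\bar u_\ell$ has changed since its last check, for some $\ell\in\mathcal L_j$.

Due indices are found using a priority queue of deadlines and, for each $\ell$, the inverted list $\{j:\ell\in\mathcal L_j\}$.

> **Algorithm 1: Computing a target point**
>
> 1. Draw the samples and compute $Q^{-1}$ and the lists. Set $J\leftarrow J_0$, $z\leftarrow\mathrm{Solve}(J)$ and $h\leftarrow\mathbf 1\in\mathbb R^n$.
> 2. For $i=1,\dots,T$:
>    - (a) Draw $D''=\lceil T((m+2)\ln(n+1)+\ln(T/p))\rceil$ independent indices with probabilities proportional to $h$. Add them to $J$ and set $z\leftarrow\mathrm{Solve}(J)$.
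>    - (b) While some $j$ is due, check it. If $t_j(z)<-K$, add $j$ to $J$ and set $z\leftarrow\mathrm{Solve}(J)$.
>    - (c) Set $y^{(i)}=z$, and let $x^{(i)}$ be the vector of Lemma 5. Double $h_j$ for every $j$ with $t_j(z)<-1/2$.
> 3. Return $\hat x=\frac1T\sum_ix^{(i)}$, $\hat y=\frac1T\sum_iy^{(i)}$ and $\hat s=c-A^\top\hat y$.

Every call to Solve in step 2(b) adds a new index to $J$, so indeed $k\le n+T$.

**Lemma 8.** *Whenever step 2(b) ends, $t_j(z)\ge-2K$ for all $j\in[n]$.*

*Proof.* For $j\in J$ this follows from Lemma 2. Otherwise let $k'$ be the current step, and let $k$ be the step at which $j$ was last checked. Then $t_j(z_k)\ge-K$, and $j$ is not due.

Put $\Delta=\sqrt{u^{k'}}-\sqrt{u^k}$. For $\ell\in\mathcal L_j$, both $u^k_\ell$ and $u^{k'}_\ell$ are at most $\bar u^k_\ell$, so
$$|u^{k'}_\ell-u^k_\ell|\le2\sqrt{\bar u^k_\ell}\,|\Delta_\ell| .$$
For $\ell\notin\mathcal L_j$, we have $|\alpha_{j\ell}|<\rho$ and
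$$|u^{k'}_\ell-u^k_\ell|\le2\sqrt{\bar u^k_\ell}\,|\Delta_\ell|+\Delta_\ell^2 .$$
By (8) and Cauchy–Schwarz,
$$|t_j(z_{k'})-t_j(z_k)|\le2\sqrt{V^k_j}\,\|\Delta\|_2+\rho\|\Delta\|_2^2 .$$
By (7) and (10), each term on the right is at most $K/2$. ∎

**Lemma 9.** *Algorithm 1 calls Solve $\widetilde O(m^{6/5})$ times. Its checks cost $\widetilde O(m^{2/5}N)$ in total.*

*Proof.* Suppose step 2(b) adds $j$ at step $k$. Then $t_j(z_{k+1})-t_j(z_k)\ge K-\frac12\ge K/2$. By (7), (8), (9) and Lemma 2,
$$K/2\le\|u^{k+1}-u^k\|_2\le2\sqrt{\Gamma(\tau_{k+1}-\tau_k)} .$$
So this happens at most $32\Gamma^2/K^2=\widetilde O(m^{6/5})$ times. There are $T+1$ other calls to Solve.

Now fix $j$, and let $V_j$ and $\bar u$ denote final values. Changes of $\bar u$ cause at most $|\mathcal L_j|\log_2(2\Gamma)$ checks of $j$. If a check is caused by a deadline, then the clock has advanced by at least $\min\{K^2/(32V_j),K/(2\rho)\}$ since the previous check of $j$. Hence $j$ is checked at most
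$$1+|\mathcal L_j|\log_2(2\Gamma)+2\Gamma\Big(\frac{32V_j}{K^2}+\frac{2\rho}K\Big)$$
times. Each check costs $\widetilde O(\nu_j)$, including the queue operations. The second term also covers the cost of traversing the inverted lists.

A single $V_j$ may be large, but (9) and Lemma 6 give
$$\sum_j\nu_jV_j\le\frac Nm\,\|\bar u\|_1=\widetilde O(N).$$
The total cost is therefore $\widetilde O\big(N(\rho^{-2}+m/K^2+m\rho/K)\big)=\widetilde O(m^{2/5}N)$. ∎

**Proof of Proposition 1.** Consider one round of step 2. By the choice of $D''$ and the bound on $|\mathcal S|$, with probability $1-p/T$ the draw in step 2(a) hits every set of $\mathcal S$ that carries more than a $1/T$ fraction of $\sum_jh_j$.

The set doubled in step 2(c) belongs to $\mathcal S$, and it is disjoint from $J$ by Lemma 2. So it carries at most a $1/T$ fraction. It follows that $\sum_jh_j\le n(1+1/T)^T\le en$ at the end. Hence each $h_j$ is doubled at most $\log_2(en)$ times. With Lemma 8, this gives
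$$\frac1T\sum_it_j(y^{(i)})_-\le\frac12+\frac{2K\log_2(en)}T\le1. \tag{11}$$
Thus $\hat s\ge-\sigma$. Averaging the conclusions of Lemma 5 gives (D1) and the other half of (D2).

If $\hat s_j\le5\sigma_j$, then (11) shows that the average of $t_j(y^{(i)})_+$ is at most $6$. Since $g(t)\ge1-t_+/12$, the average of $g(t_j(y^{(i)}))$ is at least $1/2$. Lemma 5 now gives (D3).

**Running time.** By Lemma 9, $|J|\le D+TD''+\widetilde O(m^{6/5})=\widetilde O(m^{9/5})$. So each call to Solve costs $\widetilde O(m^4)$, and all the calls together cost $\widetilde O(m^{26/5})$. The lists and the checks cost $\widetilde O(m^{2/5}N+m^3)$. The remaining work is $\widetilde O(N+m^2)$ in each of the $T=\widetilde O(m^{2/5})$ rounds. ∎

## 4 The Feasible IPM Algorithm

A long step can increase a slack by a large factor, which could change the numbers $q_j$ drastically. We therefore let the scales $\sigma$ change only by factors $1\pm O(\eta)$.

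Given $\sigma$ and $w$, use Fact A to compute $\tilde q_j\in[q_j,2q_j]$. Call $j$ *flagged* if $\tilde q_j\ge1$. An unflagged index has $q_j<1$. A flagged index has $q_j\ge1/2$, so
$$\sum_{j\text{ flagged}}w_j\le2\sum_jw_jq_j=2m. \tag{12}$$

> **Algorithm 2: Feasible IPM**
>
> **Input:** a state in $\mathcal N$ and a gap tolerance $\varepsilon_{\rm gap}>0$.
>
> While $G\mu>\varepsilon_{\rm gap}$:
> 1. Find the flagged indices, and compute $(\hat x,\hat y,\hat s)$ by Algorithm 1. Call $j$ *loose* if $\hat s_j>5\sigma_j$, and *tight* otherwise.
> 2. Set $(x,y,s)\leftarrow(1-\eta)(x,y,s)+\eta(\hat x,\hat y,\hat s)$ and $\mu\leftarrow(1-\eta/2)\mu$.
> 3. Multiply $\sigma_j$ by $1+4\eta$ if $j$ is loose, and by $1-2\eta$ if $j$ is tight.
> 4. For flagged $j$, multiply $w_j$ by $1+\eta$ if $j$ is loose, and by $2$ if $j$ is tight. For unflagged $j$, set $w_j\leftarrow(1-\delta)w_j+\delta\omega_j$.

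### 4.1 Convergence Analysis of Algorithm 2

**Lemma 10.** *If the estimates $\tilde q_j$ are correct and (D1)–(D3) hold, then the new state belongs to $\mathcal N$.*

*Proof.* Primes denote new values. Recall that $\beta\le1$ and $\eta\le1/32$.

**(N1).** The equations are preserved by (D1). Also $s'_j\ge(1-\eta)\sigma_j+\eta\hat s_j$. This is at least $(1+4\eta)\sigma_j$ for loose $j$. By (D2), it is at least $(1-2\eta)\sigma_j$ for tight $j$.

**(N2).** For loose $j$, (D2) gives
$$x'_j\sigma'_j\ge(1-2\eta)(1+4\eta)\mu w_j\ge(1+\eta)\mu w_j\ge\mu'w'_j .$$
For tight $j$, (D3) and $\Lambda=4/\eta$ give
$$x'_j\sigma'_j\ge(3-2\eta)(1-2\eta)\mu w_j\ge2\mu w_j\ge\mu'w'_j .$$
The gap $c^\top x-b^\top y$ is linear in $(x,y)$, so $x'^\top s'\le(1-\eta)G\mu+\eta G\mu/2=G\mu'$.

**(N3).** Clearly $w'\ge\omega$. By (12), $\sum_jw'_j\le(1-\delta)\overline W+\delta m+4m\le\overline W$.

**(N4).** Since $w'\ge(1-\delta)w$ and $\sigma'\le(1+4\eta)\sigma$, we have $H'\succeq(1-\delta)(1+4\eta)^{-2}H$. Therefore
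$$q'_j\le\frac{q_j}{1-\delta}\le(1+\eta)^\beta q_j\quad\text{for loose }j,$$
$$q'_j\le\frac{(1+4\eta)^2\,q_j}{(1-2\eta)^2(1-\delta)}\le2^\beta q_j\quad\text{for tight }j.$$
The first line uses $-\ln(1-\delta)\le2\delta=\beta\eta/2\le\beta\ln(1+\eta)$. In the second, the logarithm of the factor is at most $8\eta+5\eta+\eta\le\beta\ln2$.

For flagged $j$, these bounds say that $q'_j\le(w'_j/w_j)^\beta q_j$, which preserves (N4). For unflagged $j$, they give $q'_j\le2\le2(nw'_j)^\beta$. ∎

Starting with $\mu=\mu_0$, Algorithm 2 thus reaches a gap of at most $\varepsilon_{\rm gap}$ within $\lceil(2/\eta)\ln(G\mu_0/\varepsilon_{\rm gap})\rceil$ iterations. Each iteration has the cost stated in Proposition 1. It remains to construct a first state, and we begin with its weights.

**Lemma 11.** *Given any $\sigma>0$, one can find in $\widetilde O(N+m^3)$ time, with probability $1-p$, weights $w\ge\omega$ such that $\sum_jw_j\le\overline W-1$ and $q_j\le1$ for all $j$.*

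*Proof.* Start from $w=\omega$. Repeat the following $\lceil\log_2n\rceil$ times: find the flagged indices and double their weights. By (12), the total weight is then at most $m+2m\lceil\log_2n\rceil\le\overline W-1$.

The numbers $q_j$ never increase during this process. If $q_j>1$ at the end, then $j$ was flagged every time, so $w_j\ge n\omega_j\ge1$. This contradicts $w_jq_j\le1$. ∎

## 5 Infeasible IPM

For $(x^0,y^0,s^0)$ with $x^0,s^0>0$, write
$$\mathrm{gap}_0=(x^0)^\top s^0,\qquad r^0_p=Ax^0-b,\qquad r^0_d=A^\top y^0+s^0-c .$$
We assume that a number $\chi$ is given such that, for some primal-dual optimal $(x^*,y^*,s^*)$,
$$\min_jx^0_js^0_j\ge\mathrm{gap}_0/\chi,\qquad(x^*,s^*)\le\chi\,(x^0,s^0),\qquad|c-A^\top y^0|\le\chi s^0. \tag{13}$$
The first condition forces $\chi\ge n$. The infeasible starting points analyzed in [1] satisfy (13) with $\chi=n/(1-\gamma)$.

**Theorem 2.** *Assume (13), and let $0<\epsilon\le1$. With probability at least $0.9$, and within the bounds of Theorem 1, one can compute $(x,y,s)$ with $x,s>0$ such that*
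$$x^\top s\le\epsilon\,\mathrm{gap}_0,\qquad Ax-b=\theta_pr^0_p,\qquad A^\top y+s-c=\theta_dr^0_d,$$
*for some $\theta_p,\theta_d\in[0,\epsilon]$.*

*Proof.* We run Algorithm 2 on an auxiliary LP with $m+1$ rows and $n+2$ columns. The parameters $\overline W$, $G$ and $\omega$ now refer to that LP. Its column sparsity bounds are $\nu_1+1,\dots,\nu_n+1,m,1$, whose sum is $O(\mathrm{nnz}(A))$.

**Construction.** Put
$$\tilde s=\chi s^0,\qquad r_d=A^\top y^0+\tilde s-c\ge0,\qquad\Xi=(n+2)\chi^2\,\overline W,$$
$$\mu_0=\Xi\,\mathrm{gap}_0/\overline W,\qquad M=3\Xi\,\mathrm{gap}_0,\qquad\sigma=(\tilde s,M,1).$$
Apply Lemma 11 with these scales to the matrix $\begin{pmatrix}A&0&0\\ r_d^\top&0&1\end{pmatrix}$, and then add $1$ to $w_{n+1}$.

Set $\tilde x_j=\mu_0w_j/\tilde s_j$ for $j\le n$, and $r_p=A\tilde x-b$. From $1/(n+2)\le w_j\le\overline W$ and (13) we get
$$x^*\le\chi x^0\le\tilde x\le\Xi x^0,\qquad s^*\le\tilde s\le\Xi s^0,\qquad\tilde x^\top\tilde s\le\Xi\,\mathrm{gap}_0. \tag{14}$$
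The auxiliary LP has data
$$A_{\rm aux}=\begin{pmatrix}A&-r_p&0\\ r_d^\top&0&1\end{pmatrix},\qquad b_{\rm aux}=\begin{pmatrix}b\\ M+r_d^\top\tilde x\end{pmatrix},\qquad c_{\rm aux}=\begin{pmatrix}c\\ M-r_p^\top y^0\\ 0\end{pmatrix}.$$

The point $\big((\tilde x,1,M),(y^0,-1),\sigma\big)$ is strictly feasible for this LP. Its gap is at most $7\Xi\,\mathrm{gap}_0=7\mu_0\overline W\le G\mu_0$, and its $j$-th complementarity product is at least $\mu_0w_j$. So (N1)–(N3) hold.

Filling in column $n+1$ can only increase $H$, so $q_j\le1$ for $j\ne n+1$. Also $q_{n+1}\le1/w_{n+1}\le1$. Hence (N4) holds, and the state is in $\mathcal N$.

Let $\zeta=\epsilon/(10\Xi)$, and run Algorithm 2 with $\varepsilon_{\rm gap}=\zeta\,\mathrm{gap}_0$. This takes $O(\log n\cdot\log(\chi/\epsilon))$ iterations. By the choice of $p$, all subroutines succeed with probability at least $0.9$.

Let $(x',y',s')$ be the original coordinates of the final point. Let $\xi_p$ be its primal coordinate $n+1$, and let $\xi_d$ be its slack coordinate $n+2$. Feasibility in the auxiliary LP gives
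$$Ax'-b=\xi_pr_p,\qquad A^\top y'+s'-c=\xi_dr_d. \tag{15}$$

**Bounding $\xi_p$ and $\xi_d$.** For any two primal-dual feasible points of an LP, the differences $x^1-x^2$ and $s^1-s^2$ are orthogonal. That is,
$$(x^1)^\top s^2+(x^2)^\top s^1=(x^1)^\top s^1+(x^2)^\top s^2. \tag{16}$$
Extend $(x^*,y^*,s^*)$ by setting $x^*_{n+1}=y^*_{m+1}=s^*_{n+2}=0$. The auxiliary equations determine the two remaining coordinates. By (13) and (14),
$$x^*_{n+2}=M+r_d^\top(\tilde x-x^*)\ge M,$$
$$s^*_{n+1}=M+(\tilde x-x^*)^\top(c-A^\top y^0-s^*)\ge M-2\tilde x^\top\tilde s\ge\Xi\,\mathrm{gap}_0 .$$
So the extension is feasible and has zero gap. Applying (16) to it and to the final point gives $\xi_p+\xi_d\le\zeta/\Xi$.

Applying (16) to the initial and final points gives
$$x'^\top s^0+s'^\top x^0\le x'^\top\tilde s+s'^\top\tilde x\le8\Xi\,\mathrm{gap}_0. \tag{17}$$

**Output.** Return
$$(x,y,s)=(1-\zeta)\big(x'-\xi_p(\tilde x-x^0),\ y',\ s'-\xi_d(\tilde s-s^0)\big)+\zeta\,(x^0,y^0,s^0).$$
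By (15), the residuals have the required form, with $\theta_p=(1-\zeta)\xi_p+\zeta$ and $\theta_d=(1-\zeta)\xi_d+\zeta$. Both are at most $2\zeta\le\epsilon$.

By (14), $\xi_p\tilde x\le\zeta x^0$ and $\xi_d\tilde s\le\zeta s^0$. Hence $0<x\le x'+\zeta x^0$ and $0<s\le s'+\zeta s^0$. Finally, (17) yields
$$x^\top s\le(\zeta+8\Xi\zeta+\zeta^2)\,\mathrm{gap}_0\le\epsilon\,\mathrm{gap}_0 .\qquad∎$$

**Proof of Theorem 1.** Since the starting point is feasible, an optimal solution exists. By (16), $(x^*)^\top s^0+(x^0)^\top s^*=\mathrm{gap}_0$. Thus $x^*_j\le\mathrm{gap}_0/s^0_j\le\chi x^0_j$, and likewise $s^*_j\le\chi s^0_j$. Also $c-A^\top y^0=s^0$. So (13) holds with the $\chi$ of Theorem 1. As $r^0_p=0$ and $r^0_d=0$, the output of Theorem 2 is strictly feasible. ∎

## 6 Extensions

Theorem 1 applies directly to two common problems. Let $U\in\mathbb R^{m\times n}$ have rank $m$ and no zero column. In both cases the running time is $\widetilde O\big((m^{2/5}\mathrm{nnz}(U)+m^{26/5})\log(n/\epsilon)\big)$.

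**$\ell_\infty$ regression.** For $f\ne0$, minimizing $\|U^\top z-f\|_\infty$ is the dual LP
$$\max\{-\theta:\ \pm(U^\top z-f)\le\theta\mathbf 1\}.$$
The point given by $z=0$, $\theta=2\|f\|_\infty$ and $x^0=\mathbf 1/(2n)$ is strictly feasible. It has gap $2\|f\|_\infty$ and $\chi\le4n$. We therefore obtain a solution with additive error $\epsilon\|f\|_\infty$.

**Basis pursuit.** Minimizing $\|v\|_1$ subject to $Uv=b$ is problem (1) with $A=[U,-U]$ and $c=\mathbf 1$. Given any feasible $v^0\ne0$, take $y^0=0$ and $x^0=(v^0_+,v^0_-)+(\|v^0\|_1/n)\mathbf 1$. The gap is $3\|v^0\|_1$ and $\chi\le3n$. We obtain an exactly feasible $v$ with additive error $\epsilon\|v^0\|_1$.

## 7 Conclusions and Open Problems

We have shown that sparse tall or wide LPs can be solved to high accuracy with leading cost $m^{2/5}\mathrm{nnz}(A)$, from both feasible and infeasible starting points. The directions are not Newton directions, so our bounds do not apply to the algorithm of [1] itself. The result is asymptotic: we have not implemented the method or analyzed it in finite precision.

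Three questions remain. First, the additive term $m^{26/5}$ comes from solving every sampled problem from scratch, and warm starts might reduce it. Second, the two terms involving $\rho$ in (3) are what keep the exponent above $1/3$. A cheaper way to detect the effect of rapidly growing slacks would therefore improve it. Third, we do not know whether general LPs can be solved in $\widetilde O((\mathrm{nnz}(A)+\mathrm{poly}(m))\log(1/\epsilon))$ time.

## Appendix A: Proofs of the Sampling Lemmas

### A.1 Proof of Lemma 1

**(S1).** The matrices $\kappa H^{-1/2}\bar a_{i_\ell}\bar a_{i_\ell}^\top H^{-1/2}$ are independent and positive semidefinite. Each has norm at most $4\kappa$, and their sum has mean $I$. By the matrix Chernoff bound [24, Theorem 1.1], (S1) fails with probability at most $2m\,e^{-1/(32\kappa)}$.

**(S2).** Fix $j$ and let $X_\ell=\kappa\,\bar a_j^\top H^{-1}\bar a_{i_\ell}$. Then
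$$\bar a_j^\top H^{-1}r_1=\sum_\ell(X_\ell-\mathbb EX_\ell),\qquad|X_\ell|\le4\kappa,\qquad\sum_\ell\mathbb EX_\ell^2=\kappa q_j\le4\kappa .$$
By Bernstein's inequality and a union bound over $j$, (S2) fails with probability at most $2n\,e^{-1/(43\kappa)}$.

**(S3).** By (5), the left side of (S3) is nonnegative and has mean at most $G$. So (S3) holds with probability at least $1/2$. Draw $\lceil\log_2(1/p)\rceil$ independent small samples, and keep the one that minimizes this left side. For $C$ large enough, all of them satisfy (S1) and (S2) with probability $1-p$.

**(S4).** Let $\epsilon_1=G/(32\Gamma\Lambda)=\lambda\kappa/(64\Lambda)$, so that $1/\epsilon_1=\widetilde O(1)$. We have
$$g(t)=\frac1{12}\int_0^{12}\mathbf 1[t<\theta]\,d\theta .$$
It therefore suffices to show, for every $I\in\mathcal S$, that
$$\Big\|\sum_{j\in I}w_j\bar a_j-\kappa'\sum_{\ell:\,j_\ell\in I}\bar a_{j_\ell}\Big\|_*\le\epsilon_1 .$$
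Take a $1/2$-net of the unit sphere of $\|\cdot\|_H$ with at most $5^m$ points. It is enough to bound the inner product of this vector with each net point $f$ by $\epsilon_1/2$.

The variables $X_\ell=\kappa'\mathbf 1[j_\ell\in I]\,\bar a_{j_\ell}^\top f$ satisfy $|X_\ell|\le2\kappa'$ and $\sum_\ell\mathbb EX_\ell^2\le\kappa'$. By Bernstein's inequality and a union bound, the failure probability is at most
$$2\cdot5^m(n+1)^{m+2}\exp\big(-\epsilon_1^2/(16\kappa')\big).$$
This is at most $p$ for some $D'=W/\kappa'=O(Wm\,\epsilon_1^{-2}\log(n/p))=\widetilde O(m^2)$. ∎

### A.2 Proof of Lemma 7

Label the indices in $[D]$ by distinct strings of $b_0=\lceil\log_2D\rceil$ bits. Give each index an independent random sign, and hash it independently to one of $R=\lceil16b_0/\rho^2\rceil$ buckets.

For each bucket, bit position and bit value, form the signed sum of $\alpha_{j\ell}$ over the indices $\ell$ in that bucket whose label has that value in that position. Decode one label from each bucket by choosing, in every position, the value whose sum is larger in magnitude. Add all valid decoded labels to $\mathcal L_j$.

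Suppose $|\alpha_{j\ell}|\ge\rho$, and consider the $2b_0$ sums for the bucket of $\ell$. In each of them, the contribution of the other indices has second moment at most $\|\alpha_j\|_2^2/R\le1/R$. By Chebyshev's inequality and a union bound, all these contributions have magnitude less than $\rho/2$ with probability at least $1/2$. In that event $\ell$ is decoded.

Repeating the construction $\lceil\log_2(nD/p)\rceil$ times independently finds all such pairs $(j,\ell)$ with probability $1-p$.

All the sums are entries of $\Phi\alpha_j$, for a single matrix $\Phi$ with $\widetilde O(\rho^{-2})$ rows. We form $\kappa\Phi BQ^{-1}$ once, in $\widetilde O(m^3)$ time. Multiplying it by $\bar a_j$ and decoding then takes $\widetilde O(\rho^{-2}\nu_j)$ time for each $j$. ∎
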